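\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assV}{Assumption (V)}
\newtheorem*{assI}{Assumption (I)}
\newtheorem*{assD}{Assumption (D)}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathsf A}
\newcommand{\Bs}{\mathsf B}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Rs}{\mathsf R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\dv}{\operatorname{div}_\nu}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
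\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{\scshape The inertial Dean--Kawasaki model for strongly interacting particles: derivation and fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The inertial Dean--Kawasaki model is a stochastic system for the density and the momentum density of Langevin particles. Its derivation rests on an assumption of local equilibrium. We prove this assumption, with a polynomial rate and in any dimension, for particles with quadratic kinetic energy and a repulsive potential acting on the interparticle scale, at low but fixed density.

In the inertial regime we add a momentum-conserving thermostat, whose strength may vanish in the limit. We derive the damped isothermal Euler equations. We then show that the linearised model gives the moderate deviations around every smooth flow, and the Gaussian fluctuations at equilibrium. Without the thermostat, and for friction as weak as $L^{-1+\alpha}$ in a box of size $L$, we derive the overdamped model. For friction that vanishes more slowly, we obtain its non-equilibrium central limit theorem in dimensions $d\le3$.
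\end{abstract}

\section{Introduction}

Fluctuating hydrodynamics replaces a large particle system by a stochastic equation for a few fields. For particles with inertia in a heat bath, the standard equation is the \emph{inertial Dean--Kawasaki model} (see~\cite{Lut})
\begin{equation}\label{DK}
\partial_t\rho=-\nabla\cdot j,\qquad
m^2\Big(\partial_tj+\nabla\cdot\frac{j\otimes j}{\rho}\Big)=-\gamma_0j-\nabla P(\rho)+\rho E+\ep^{d/2}\sqrt{2\gamma_0\rho}\,\xi .
\end{equation}
Here $\rho$ is the density, $j$ the momentum density, $P$ the thermodynamic pressure, $E$ an external force, and $\xi$ a space-time white noise. The number of particles is of order $\ep^{-d}$, and $m$ is a Mach number. For $m=0$ one recovers the overdamped equation of~\cite{Dean,Kaw}.

Three difficulties stand between~\eqref{DK} and a theorem. Firstly, with white noise, related equations have only atomic solutions~\cite{KLR,MRZ}. The model must therefore be regularised, or read as a description of small fluctuations. Secondly, the noise of the particle system is not a function of $(\rho,j)$. Thirdly, neither is its momentum flux. Cornalba, Shardlow and Zimmer~\cite{CSZ,CSZ2} addressed the first two points for particles of finite width, and closed the flux by an approximation without an error estimate. Later work gave accurate error bounds for overdamped particles~\cite{CF,CFIR,DKP,DJP} and a solution theory in phase space~\cite{HWZ}. In all these papers the interaction is absent or of mean-field type. The third difficulty is our subject. We consider interactions on the interparticle scale, for which $P$ depends on the microscopic correlations.

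For such interactions, the diffusive hydrodynamic limit of Langevin particles with fixed friction was obtained in~\cite{OV,Tre}. Fluctuations are known at equilibrium, for Brownian~\cite{Spo86} and for Langevin particles~\cite{OT}; a formal derivation of the overdamped model is in~\cite{Saha}. Olla, Varadhan and Yau~\cite{OVY} derived the Euler equations, including the energy equation, from Hamiltonian dynamics with weak conservative noise. Their result has no rate and requires a modified kinetic energy. Fluctuations away from equilibrium are a long-standing problem~\cite[Conjecture II.3.6]{Spo}. They are known for certain lattice models~\cite{CY,JM,LS} and for weakly anharmonic chains~\cite{Xu}. We are not aware of such a result for inertial particles moving in space at fixed density, nor of a rate for their Euler limit.

We use Yau's relative entropy method~\cite{Yau}, together with the idea of Jara and Menezes~\cite{JM} of transporting a degree-two error along a flow. Two obstacles are specific to our setting. The reference measures are continuum Gibbs measures, in which crowded regions obstruct transport. Moreover, the noise acts on the momenta only, and may be vanishingly weak. We overcome both by writing the pressure defect as the divergence of an explicit Lipschitz vector field $v$ on configuration space, up to a remainder controlled by the entropy. We then apply It\^o's formula to $p\cdot v$. Test functions of this form are a familiar device in hypocoercivity, see for instance~\cite{AAMN}.

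\subsection{The particle system and the formal derivation}

Let $L$ be large, $\ep=1/L$, and $\Lambda=\mathbb R^d/L\mathbb Z^d$. We consider particles of unit mass at unit temperature, with positions $q_i\in\Lambda$ and momenta $p_i\in\mathbb R^d$. Time is accelerated by a factor $\tau$:
\begin{equation}\label{Lang}
dq=\tau p\,dt,\qquad dp=\tau\,(F+\ep E-\Gamma p)\,dt+\sqrt{2\tau\Gamma}\,d\beta .
\end{equation}
Here $\beta$ is a standard Brownian motion, $F_i=-\sum_{j\neq i}\nabla V(q_i-q_j)$, $E_i=E(t,\ep q_i)$, and
\[
\Gamma=\gamma I+\A,\qquad (\A a)_i=\sum_j\kappa(q_i-q_j)(a_i-a_j).
\]
The constant $\gamma$ is the Langevin friction. The matrix $\A$ is the isotropic version~\cite{JPK} of the thermostat of dissipative particle dynamics~\cite{EW}, which conserves momentum. We set $m=L/\tau$, $\gamma_0=\gamma Lm$, and
\[
\rho_\ep=\ep^d\sum_i\delta_{\ep q_i},\qquad j_\ep=\frac{\ep^d}{m}\sum_ip_i\,\delta_{\ep q_i}.
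\]

\emph{Step 1.} It\^o's formula gives $\partial_t\rho_\ep=-\nabla\cdot j_\ep$ and, for a smooth vector field $\varphi$ on $[0,T]\times\mathbb T^d$,
\begin{gather}\label{mom}
m^2d\la j_\ep,\varphi\ra=\big[\la j_\ep,m^2\partial_t\varphi-\gamma_0\varphi\ra+\la\rho_\ep,E\cdot\varphi\ra+\mathcal T(\varphi)\big]dt+d\mathcal M(\varphi),\\
\mathcal T(\varphi)=\ep^d\sum_i\big[p_i\otimes p_i:\nabla\varphi(\ep q_i)+L(F-\A p)_i\cdot\varphi(\ep q_i)\big].\nonumber
\end{gather}

\emph{Step 2.} The martingale $\mathcal M(\varphi)$ has quadratic variation
\begin{equation}\label{QV}
2\ep^d\int_0^t\big[\gamma_0\la\rho_\ep,|\varphi|^2\ra+\ep^dmL\,\varphi\cdot\A\varphi\big]ds .
\end{equation}
The first term matches the noise in~\eqref{DK}, and the second is of lower order.

\emph{Step 3.} Assuming local equilibrium, one replaces the flux $\mathcal T$ by $P(\rho)I+m^2j\otimes j/\rho$. This is the step to be justified. Near a smooth profile $(\rho,j=\rho u)$, the first order expansion of the closed flux is
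\[
\mathcal T^{\rm lin}(\varphi)=\la P(\rho)+P'(\rho)(\rho_\ep-\rho),\nabla\cdot\varphi\ra+m^2\la u\otimes j_\ep+j_\ep\otimes u-\rho_\ep u\otimes u,\nabla\varphi\ra .
\]
We call $\cR_t(\varphi)=\int_0^t(\mathcal T-\mathcal T^{\rm lin})(\varphi)\,ds$ the \emph{closure error}.

\subsection{Summary of the paper and main results}

The hypotheses are given in Subsection~\ref{ss:ass}. Assumption~(V) asks for a repulsive potential and a smooth profile in the region where the Mayer series converges. The other two assumptions describe the regimes, each with a parameter $\alpha\in(0,1)$.
\begin{itemize}
\item Assumption~(I) is the inertial regime. Here $m=1$, the friction is $\gamma_0/L$, and $(\rho,j)$ solves the damped isothermal Euler system, that is,~\eqref{DK} without noise.
\item Assumption~(D) is the diffusive regime. There is no thermostat, $\gamma\ge L^{-1+\alpha}$, $m=1/(\gamma L)$, and $\partial_t\rho=\Delta P(\rho)-\nabla\cdot(\rho E)$.
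\end{itemize}
Let $\nu_t$ be the local Gibbs measure~\eqref{psi} of the profile, and $\PP$ the law of~\eqref{Lang} on $[0,T]$ started from $\nu_0$. We write $H$ for the relative entropy, and set
\[
e_L=L^{-\alpha/7}\ \text{ under (I)},\qquad e_L=m^{\min(d,2)}\ \text{ under (D)}.
\]

\begin{theorem}[Local equilibrium and closure]\label{T1}
Let $d\ge1$. Assume (V), and either (I) or (D). Let $g$ and $\varphi$ be smooth. There is $C$ such that, with $C_L=\exp(C\sqrt{\log L})$, the following holds for large $L$ and all $t\le T$.
\begin{enumerate}
\item For every law $\Q$ on path space, with marginals $\mu_t$,
\[
H(\mu_t|\nu_t)\le C_L\big(H(\Q|\PP)+L^de_L\big).
\]
In particular, $\E|\la\rho_\ep(t)-\rho(t),g\ra|\le C_L\sqrt{e_L}$. Under (I), the same bound holds for $j_\ep-j$.
\item The closure error satisfies $\ \log\E\exp\big(L^d|\cR_t(\varphi)|/C_L\big)\le CL^de_L$.
\end{enumerate}
\end{theorem}

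Part 1 covers other initial laws $\mu_0$, since then $H(\Q|\PP)=H(\mu_0|\nu_0)$. The linearisation of~\eqref{DK} is
\begin{equation}\label{lin}
\begin{gathered}
\partial_t\tilde\rho=-\nabla\cdot\tilde\jmath,\\
m^2\big(\partial_t\tilde\jmath+\nabla\cdot(u\otimes\tilde\jmath+\tilde\jmath\otimes u-\tilde\rho\,u\otimes u)\big)=-\gamma_0\tilde\jmath-\nabla(P'(\rho)\tilde\rho)+\tilde\rho E+\sqrt{2\gamma_0\rho}\,\xi .
\end{gathered}
\end{equation}
At time $0$, let $\tilde\rho$ and $\tilde\jmath-u\tilde\rho$ be independent white noises of variances $\rho/P'(\rho)$ and $\rho I$. Given finitely many times $t_k\le T$ and smooth test functions $g_k,\varphi_k$, put
\[
\cX_\ep=\sum_k\la(\rho_\ep-\rho)(t_k),g_k\ra+\la(j_\ep-j)(t_k),\varphi_k\ra,\qquad
\tilde\cX=\sum_k\la\tilde\rho(t_k),g_k\ra+\la\tilde\jmath(t_k),\varphi_k\ra .
\]

\begin{theorem}[Fluctuations in the inertial regime]\label{T2}
Let $d\ge1$, assume (V) and (I), and take $m=1$ in~\eqref{lin}.
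\begin{enumerate}
\item If $L^{\delta_0}e_L\le a_L\le L^{-\delta_0}$ for some $\delta_0>0$, then
\begin{equation}\label{Lap}
\lim_{L\to\infty}\frac1{a_L^2L^d}\log\E\exp(a_LL^d\cX_\ep)=\frac12\Var\tilde\cX .
\end{equation}
Hence $\log\PP(\cX_\ep\ge a_Lx)\sim-a_L^2L^dx^2/(2\Var\tilde\cX)$ for $x>0$, provided $\Var\tilde\cX>0$.
\item If $\rho$ is constant and $u=E=0$, then $L^{d/2}\cX_\ep\to\tilde\cX$ in law.
\end{enumerate}
\end{theorem}

In case 2,~\eqref{lin} is the stochastic damped wave equation of~\cite{CSZ} linearised at a constant state, with $P'(\rho)$ in place of the temperature.

\begin{theorem}[Fluctuations in the diffusive regime]\label{T3}
Assume (V) and (D). Take $m=0$ in~\eqref{lin} and $\varphi_k=0$. Then~\eqref{Lap} holds for $L^{\delta_0}e_L\le a_L\le L^{-\delta_0}$. Suppose moreover that $d\le3$ and $\gamma\ge L^{-b}$, with $b<1/2$ for $d\le2$ and $b<1/4$ for $d=3$. Then the finite-dimensional laws of $L^{d/2}(\rho_\ep-\rho)$ converge to those of the solution of
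\[
\partial_t\tilde\rho=\Delta(P'(\rho)\tilde\rho)-\nabla\cdot(\tilde\rho E)-\nabla\cdot(\sqrt{2\rho}\,\xi).
\]
\end{theorem}

\begin{rem}
Without a mechanism such as the thermostat, the inertial model can be false. Take the ideal gas $V=\kappa=E=0$ at equilibrium, with $\tau=L$ and $\gamma=\gamma_0/L$. The time correlation of the density mode with wave vector $k$ is then $\exp(-|k|^2(\gamma_0t-1+e^{-\gamma_0t})/\gamma_0^2)$, which is positive. Equation~\eqref{lin} predicts a solution of $y''+\gamma_0y'+|k|^2y=0$, which changes sign when $2|k|>\gamma_0$.
\end{rem}

\begin{rem}
Our results concern low densities and smooth profiles, and they identify the noise through the linearised equation. Away from equilibrium, in the inertial regime,~\eqref{Lap} does not reach the central limit scale $L^{-d/2}$. For $d\ge2$ we expect that reaching it requires viscous corrections to the profile. The exponent $\alpha/7$ is not optimised.
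\end{rem}

Section~\ref{s:static} constructs the vector field $v$. Section~\ref{s:dyn} proves Theorem~\ref{T1}, and Section~\ref{s:fl} proves Theorems~\ref{T2} and~\ref{T3}. Appendix~\ref{app} contains auxiliary tools.

\section{Basic notation and assumptions}

\subsection{Basic notation}

The constants $c,C$ may depend on all the data and on the test functions, but not on $L$, which is always large. We set $K=C_0\sqrt{\log L}$, with $C_0$ a large constant. We write $C_L$ for any quantity of the form $e^{CK}$, so that $\log L\le C_L=L^{o(1)}$.

A function $\varphi$ on $\mathbb T^d$ is identified with $\varphi(\ep\,\cdot)$ on $\Lambda$ and with the vector $(\varphi(\ep q_i))_i$. For such functions, $\nabla$ is the gradient on $\mathbb T^d$. We set $D_t=\partial_t+u\cdot\nabla$.

We write $N$ for the number of particles and $\omega=\sum_i\delta_{q_i}$. The configurations with a particle added or removed at $x$ are $\omega\pm x$, and $D_xY(\omega)=Y(\omega+x)-Y(\omega)$. The entropy inequality $\int Yd\mu\le H(\mu|\nu)+\log\nu(e^Y)$ is used throughout.

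\subsection{Assumptions on the Langevin dynamics}\label{ss:ass}

Let $\hat V=1-e^{-V}$ and $C_V=\int\hat V$. For $V\ge0$ and $e^\lambda C_V<1/e$, the pressure $\mathsf p(\lambda)$ at activity $e^\lambda$ is given by the convergent Mayer series, and $\mathsf p''>0$~\cite{Rue}. The equation of state is defined by $\rho=\mathsf p'(\lambda)$ and $P(\rho)=\mathsf p(\lambda)$. Thus $P'=\rho/\mathsf p''$ and $\nabla P(\rho)=\rho\nabla\lambda$.

\begin{assV}
The potential $V\in C^\infty(\mathbb R^d)$ is even, non-negative, supported in $\{|x|\le R\}$, and $V(0)>0$. The fields $E,\lambda,u$ are smooth on $[0,T]\times\mathbb T^d$, and $\vartheta:=C_V\max e^\lambda<1/e$. The density $\rho=\mathsf p'(\lambda)$ satisfies $\partial_t\rho+\nabla\cdot(\rho u)=0$, that is, $D_t\lambda=-P'(\rho)\nabla\cdot u$.
\end{assV}

\begin{assI}
We have $\tau=L$, $\gamma=\gamma_0/L$ with $\gamma_0>0$ fixed, and $D_tu+\nabla\lambda+\gamma_0u=E$. The kernel $\kappa$ is smooth and even on $\Lambda$, may depend on $L$, and satisfies
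\[
0\le\kappa(x)\le\alpha^{-1}(1+|x|)^{-d-3},\qquad \kappa(x)\ge L^{-1+\alpha}\ \text{ for }|x|\le L^\alpha .
\]
\end{assI}

\begin{assD}
We have $\kappa=0$, $L^{-1+\alpha}\le\gamma\le1/\alpha$, $\tau=\gamma L^2$, and $u=E-\nabla\lambda$. In particular $\gamma_0=1$.
\end{assD}

The periodisation of $L^{-b}(1+|x|^2)^{-k/2}$ is admissible in (I) for any $k\ge d+3$ and $0\le b<1$. For $b>0$, the dynamics is asymptotically Hamiltonian on the microscopic time scale. Under (D) with $E=0$, the maximum principle shows that the condition on $\vartheta$ needs to be checked only at time $0$.

Let $\zeta_i=p_i-mu(t,\ep q_i)$. On the $N$-particle phase space, the grand canonical local Gibbs measure $\nu_t$ has density
\begin{equation}\label{psi}
\psi_t=\frac{1}{\Xi_t\,N!\,(2\pi)^{dN/2}}\exp\Big(-\sum_{i<j}V(q_i-q_j)+\sum_i\lambda(t,\ep q_i)-\frac12|\zeta|^2\Big).
\end{equation}
We drop $t$ when it is fixed, and write $\bar Y=Y-\nu(Y)$. Put
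\[
z(x,\omega)=\exp\Big(\lambda(\ep x)-\sum_{y\in\omega}V(x-y)\Big),\qquad
\delta(a)=\sum_{x\in\omega}a(x,\omega-x)-\int a(x,\omega)z(x,\omega)\,dx,
\]
and $\dv v=\sum_i[\nabla_{q_i}\cdot v_i+(F_i+\ep\nabla\lambda(\ep q_i))\cdot v_i]$. The Georgii--Nguyen--Zessin formula and ordinary integration by parts read
\begin{equation}\label{ibp}
\nu(Y\delta(a))=\nu\int a\,z\,D_xY\,dx,\qquad \nu(Y\dv v)=-\nu(v\cdot\nabla_qY).
\end{equation}

Finally, we partition $\Lambda$ into equal cubic cells $\Delta$ with side of order one, so small that $V(x-y)\ge V(0)/2$ within a cell. With $N_\Delta=\omega(\Delta)$ and a small constant $c_0$, let
\[
\cN_0=\sum_\Delta N_\Delta^2,\qquad \cN=\sum_\Delta N_\Delta^2\,\mathbf 1\{N_\Delta\ge c_0K\}.
\]

\section{Decomposition of the pressure defect}\label{s:static}

For a smooth vector field $\varphi$, the configurational part of the flux and its defect are
\[
\Sigma_\varphi=\la\omega,\nabla\cdot\varphi\ra+LF\cdot\varphi,\qquad G_\varphi=\Sigma_\varphi-\la\omega,P'(\rho)\nabla\cdot\varphi\ra .
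\]
We first compute the mean of $G_\varphi$ and show that it is almost orthogonal to the density.

\begin{lemma}\label{l:orth}
We have $\nu(\Sigma_\varphi)=-\nu\la\omega,\varphi\cdot\nabla\lambda\ra$ and
\[
\nu(G_\varphi)=L^d\int(P-P'\rho)\nabla\cdot\varphi+O(L^{d-2}).
\]
For Lipschitz $h$ on $\Lambda$, we have $|\Cov(G_\varphi,\la\omega,h\ra)|\le C\ep\int_\Lambda|h|$.
\end{lemma}

\begin{proof}
Note that $\dv(L\varphi)=\Sigma_\varphi+\la\omega,\varphi\cdot\nabla\lambda\ra$. This gives the first claim, and the second follows from Lemma~\ref{l:Mayer} and $\nabla P=\rho\nabla\lambda$. In the notation of that lemma,~\eqref{ibp} gives
\[
\Cov(\Sigma_\varphi,\la\omega,h\ra)=\int h\,\big(\rho_1\nabla\cdot\varphi+L\varphi\cdot\nabla_x\rho_1-\mathcal C[\varphi\cdot\nabla\lambda]\big)dx .
\]
Constant fields $\varphi$ have $\Sigma_\varphi=0$, so $L\nabla_x\rho_1=\mathcal C[\nabla\lambda]$. The bracket therefore equals $\rho\nabla\cdot\varphi+O(\ep)$, and so does $\mathcal C[P'\nabla\cdot\varphi]$.
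\end{proof}

\begin{prop}\label{p:dec}
Let $2\le r\le L/8$, $L/r\in\mathbb N$, $r^d\le L^2$, and $D=\max(d,2)$. There is a vector field $v=(v_i(t,q))_i$, Lipschitz in $(t,q)$ and zero for $N>L^{2d}$, with the following properties. Set
\[
\Rs=\bar G_\varphi-\dv v,\qquad M=(M_{ij}),\quad M_{ij}=\nabla_{q_j}v_i .
\]
Let $\mu$ be a probability measure with a density, and $\Bs=H(\mu|\nu)+(L/r)^d$.
\begin{enumerate}
\item $\int|\Rs|\,d\mu\le CK\Bs$.
\item $\|M\|_{\rm op}\le C_Lr^{D}$. If $\max_j|a_j|\le1$, then $\int(|v|^2+\|M\|_{\rm HS}^2+r^{-d}|Ma|^2)\,d\mu\le C_Lr^D\Bs$.
\item $|v_i|+|\partial_tv_i|+L|\sum_jM_{ij}|\le C_Lr$ and $\sum_j|M_{ij}|\le C_Lr^{d+1}$. Moreover, $|M_{ij}|\le C_Lre^{-c|q_i-q_j|}$ if $|q_i-q_j|\ge Cr$.
\item If $r\ge L^c$, then $\nu(|\Rs|)\le CK(L/r)^{d/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $N>L^{2d}$, then $\cN_0\le2\cN$ and $|\bar G_\varphi|\le C\cN$. This is covered by the bounds below, so the construction is needed only for $N\le L^{2d}$.

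\emph{Step 1: Blocks.} Let $r_k=2^{k-n}r$ for $0\le k\le n$, where $r_0\in[1,2)$. Let $\cB_k$ be the family of closed cubes $B$ of side $2r_k$ with centres $b\in r_k\mathbb Z^d$. Put
\[
\theta_B(x)=\prod_{l=1}^d(1-|x_l-b_l|/r_k)_+,\qquad |B|:=\int\theta_B=r_k^d .
\]
Each level is a partition of unity. For $B\in\cB_k$ we have $\theta_B=\sum_{B'\in\cB_{k-1}}c_{BB'}\theta_{B'}$, with $c_{BB'}\in\{0\}\cup[2^{-d},1]$ and $\sum_Bc_{BB'}=1$. We call $B'$ a child of $B$ if $c_{BB'}>0$. Each block above level $0$ is the union of its children.

Let $\eta(x)=e^{-c_1|x|}$ be as in Lemma~\ref{l:rep}. Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
n_B=\max_{y\in B}\sum_{x\in\omega}\eta(y-x),\qquad \chi_B=\chi(n_B/K),\qquad \mathcal S=\{B\in\cB_0:n_B>K\}.
\]
For $B\in\cB_0$ we have $n_B\le C\sum_\Delta e^{-c_1\operatorname{dist}(B,\Delta)}N_\Delta$. If $c_0$ is small, the cells with $N_\Delta<c_0K$ contribute at most $K/2$. The Cauchy--Schwarz inequality then gives
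\begin{equation}\label{crowd}
K^2|\mathcal S|\le\sum_{B\in\mathcal S}n_B^2\le C\cN .
\end{equation}

\emph{Step 2: Truncation and representation.} We have $G_\varphi=\la\omega,g_1\ra+\sum_{x\ne y\in\omega}g_2(x,y)$, where
\[
g_1=(1-P')\nabla\cdot\varphi,\qquad g_2(x,y)=-\tfrac L2\nabla V(x-y)\cdot(\varphi(\ep x)-\varphi(\ep y)).
\]
Both functions are bounded in $C^1$. Let $\phi_1$ be a smooth probability density supported in the unit ball. Let $0\le\phi_2\in C_c^\infty$ equal $1$ on the ball of radius $R+1$, and put $n_0(w)=\sum_{x\in\omega}\phi_2(w-x)$. Define
\[
G^K=\la\omega,g_1\ra+\int\chi(n_0(w)/K)\sum_{x\neq y\in\omega}\phi_1(w-x)g_2(x,y)\,dw .
\]
The inner sum is at most $Cn_0(w)^2$. As in~\eqref{crowd}, $|G_\varphi-G^K|\le C\cN$. Also, $|D_xG^K|+|\nabla_xD_xG^K|\le CK$, and $D_xD_yG^K=0$ for $|x-y|>C$. Lemma~\ref{l:rep} gives $\overline{G^K}=\delta(f)$ with $|f|+|\nabla_xf|\le CK$. The function $s=fz$ satisfies
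\begin{equation}\label{sb}
|s|\le CK,\qquad |D_ys(x,\omega)|+|\nabla_yD_ys(x,\omega)|\le CK\eta(x-y).
\end{equation}
Define
\[
X_B=\int\theta_Bs,\quad Z_B=\int\theta_Bz,\quad N_B=\la\omega,\theta_B\ra,\quad \pi_B=\frac{\theta_Bz}{Z_B},\quad f_B=\frac{X_B}{Z_B}.
\]
Then $|f_B|\le CK$ and $c|B|\le\nu(Z_B)=\nu(N_B)\le C|B|$. By~\eqref{ibp}, $\nu(X_B)=\Cov(G^K,N_B)$. The same formula bounds $|\Cov(G_\varphi-G^K,N_B)|$ by $C|B|\sup_x\nu(\cN(\omega+x))$. Lemmas~\ref{l:orth} and~\ref{l:crowd} thus give
\begin{equation}\label{meanX}
|\nu(X_B)|\le C\ep|B|,\qquad\text{where }\ \ep^2|B|\le1 .
\end{equation}

\emph{Step 3: Concentration.} Let
\[
\Psi_B=1+\sum_{Y}\min(Y^2/|B|,|Y|),\qquad Y\in\{\bar X_B/K,\ \bar Z_B,\ \bar N_B\}.
\]
We claim that every family $\mathcal F$ of blocks with $\sum_{\mathcal F}\theta_B\le2^d$ satisfies
\begin{equation}\label{conc}
\log\nu\Big(\exp\Big(c\sum_{B\in\mathcal F}\Psi_B\Big)\Big)\le C|\mathcal F| .
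\end{equation}
By H\"older's inequality we may treat one of the three types $Y_B$ at a time. Put $y_B=Y_B/\sqrt{|B|}$. For integers $|l_B|\le\sqrt{|B|}$,~\eqref{sb} and Lemma~\ref{l:rep} give $\log\nu(\exp\sum l_By_B)\le C_1\sum l_B^2$. Moreover,
\[
\min(Y_B^2/|B|,|Y_B|)\le C+C\max_{|l|\le\sqrt{|B|}}\big(ly_B-(C_1+1)l^2\big).
\]
Bounding the exponential of each maximum by a sum over $l$ proves~\eqref{conc}.

\emph{Step 4: The vector field.} We transport the signed mass $s$ to ever larger blocks, and stop when a block is crowded. With the flux $w[\cdot,\cdot]$ of Lemma~\ref{l:flux}, set
\[
w^B=\chi_B\,w[\theta_Bs,\pi_B]\quad(B\in\cB_0),\qquad
w^B=\chi_B\sum_{B'}c_{BB'}X_{B'}\,w[\pi_{B'},\pi_B]\quad(\text{otherwise}).
\]
Define $v=\sum_Bv^B$ by $v_i^B=(w^B/z)(q_i,\omega-q_i)$. Since $\int\nabla_x\cdot w^B=0$, we have $\dv v^B=\delta(\nabla_x\cdot w^B/z)$.

Put $\alpha_{B'}=\chi_{B'}-\sum_Bc_{BB'}\chi_B\ge0$ below the top level, and $\alpha_B=\chi_B$ on the top level. The divergences telescope:
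\[
s=\sum_B\nabla_x\cdot w^B+\sum_{B\in\cB_0}(1-\chi_B)\theta_Bs+\sum_B\alpha_BX_B\pi_B .
\]
Consequently,
\begin{equation}\label{Rem}
\Rs=\overline{G_\varphi-G^K}+\sum_{B\in\cB_0}\delta\big((1-\chi_B)\theta_Bf\big)+\sum_B\delta(\alpha_Bf_B\theta_B).
\end{equation}
We carry out this construction for every translate of the grid, and average over the translates. The bounds of Steps 5--7 are uniform in the translate and are preserved by averaging.

\emph{Step 5: Proof of 1.} By~\eqref{crowd} and Lemma~\ref{l:crowd}, the first two terms in~\eqref{Rem} are at most $C(\cN+1)$. For the last term, write
\begin{align*}
\delta(\alpha_Bf_B\theta_B)={}&\alpha_Bf_B(N_B-Z_B)+\alpha_B\sum_{x\in\omega}\theta_B(x)\big[f_B(\omega-x)-f_B(\omega)\big]\\
&+\sum_{x\in\omega}\theta_B(x)\big[\alpha_B(\omega-x)-\alpha_B(\omega)\big]f_B(\omega-x).
\end{align*}
We distinguish whether or not $Z_B\ge\nu(Z_B)/2$. If not, then $|\bar Z_B|\ge c|B|$ and $\Psi_B\ge c|B|$. In both cases~\eqref{meanX} gives
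\begin{equation}\label{fB}
|f_B|\le CK\min\big(1,\ \ep+(|\bar X_B|/K+|\bar Z_B|)/|B|\big).
\end{equation}
Since $N_B-Z_B=\bar N_B-\bar Z_B$, the first term is at most $CK\alpha_B\Psi_B$. Next, $|f_B(\omega-x)-f_B(\omega)|\le CK\min(1,1/Z_B)$. The same distinction gives $N_B\min(1,1/Z_B)\le C\Psi_B$. So the second term obeys the same bound.

For the third term, let $y^*$ be a maximiser in the definition of $n_B(\omega)$. Then $0\le n_B(\omega)-n_B(\omega-x)\le\eta(y^*-x)\le1$, and therefore
\[
\sum_{x\in\omega}|\chi_B(\omega-x)-\chi_B(\omega)|\le C\,\mathbf 1\{n_B>K\}.
\]
At most $C|\mathcal S|\log L\le C\cN$ blocks have $n_B>K$. Altogether,
\begin{equation}\label{Rb}
|\Rs|\le CK\Big(1+\cN+\sum_B\alpha_B\Psi_B\Big).
\end{equation}

It remains to deal with the randomness of the weights $\alpha_B$. For $A\subset\cB_0$, let $\chi_B^A$ be the indicator that neither $B$ nor any of its descendants lies in $A$. Define $\alpha_B^A$ from $\chi^A$ as above, and let $\mathcal F(A)=\{B:\alpha^A_B>0\}$. Then $\alpha_B^A\in\{0\}\cup[2^{-d},1]$ and $\sum_B\alpha^A_B\theta_B\le1$, so~\eqref{conc} applies to $\mathcal F(A)$. Also, $|\mathcal F(A)|\le(L/r)^d+C|A|\log L$.

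Since $\chi(t)=\int_1^2\mathbf 1\{t\le\sigma\}|\chi'(\sigma)|d\sigma$, the family $(\alpha_B)$ is an average of families $(\alpha_B^A)$ with $A\subset\mathcal S$. Hence
\[
\sum_B\alpha_B\Psi_B\le K^2|\mathcal S|+\Psi^*,\qquad \Psi^*=\max_{A\subset\cB_0}\Big(\sum_{B\in\mathcal F(A)}\Psi_B-K^2|A|\Big).
\]
For large $C_0$, a union bound gives
\[
\nu(e^{c\Psi^*})\le e^{C(L/r)^d}\big(1+e^{C\log L-cK^2}\big)^{|\cB_0|}\le e^{C(L/r)^d}.
\]
Now~\eqref{crowd}, \eqref{Rb}, Lemma~\ref{l:crowd} and the entropy inequality prove 1.

\emph{Step 6: Proof of 2 and 3.} Put $\eta_B(y)=\int_B\eta(x-y)dx$. Then $\max_{x\in B}\eta(x-y)\le C\eta_B(y)$ and $\sum_{B\in\cB_k}\eta_B\le C$.

Fix $B\in\cB_k$ and a configuration with $\chi_B\ne0$. Then $\sum_{y\in\omega}\eta_B(y)\le CKr_k^d$. On $B$ we have $1/C_L\le z\le C$ and $|\nabla_xz|\le CK$. Let $B'$ be $B$ or a child of $B$. For $y\in\omega$, we have almost everywhere
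\begin{gather*}
|\pi_{B'}|+|\nabla_x\pi_{B'}|\le C_Lr_k^{-d},\qquad |\nabla_yX_{B'}|\le CK\eta_B(y),\qquad |\nabla_y\chi_B|\le C\eta(y^*-y),\\
|\nabla_y\pi_{B'}(x)|\le C_Lr_k^{-d}\big(\mathbf 1\{|x-y|\le R\}+r_k^{-d}\big)\eta_B(y).
\end{gather*}
Let $\mathsf X=1+\max|X_{B'}|$, with the maximum over the children, and $\mathsf X=1$ if $k=0$. For $\mathsf v=w^B/z$, Lemma~\ref{l:flux} gives
\begin{align*}
|\mathsf v|+|\nabla_x\mathsf v|&\le C_L\mathsf Xr_k^{1-d},\\
|\nabla_y\mathsf v(x)|&\le C_L\big[\mathsf Xr_k^{1-d}(\eta(y^*-y)+\eta(x-y))+(r_k^{1-d}+\mathsf Xr_k^{-d})\eta_B(y)\big].
\end{align*}
Removing one particle changes $\mathsf X$ by at most $CK$. At most $CKr_k^d$ indices $i$ have $v^B_i\ne0$. Writing $M^B_{ij}=\nabla_{q_j}v_i^B$, we obtain
\[
\sigma_B:=|v^B|^2+\sum_{i,j}\frac{|M^B_{ij}|^2}{\eta_B(q_j)}\le C_L\big(\mathsf X^2r_k^{2-d}+\mathsf X^2+r_k^2\big).
\]
We have $\mathsf X\le CKr_k^d$. For $k\ge1$,~\eqref{meanX} also gives $\mathsf X^2\le C_Lr_k^d\sum_{B'}\Psi_{B'}$. Hence $\sigma_B\le C_Lr^{D+d}$. Applying~\eqref{conc} to each level,
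\[
\int\sum_B\sigma_B\,d\mu\le C_L\sum_kr_k^D\big(H(\mu|\nu)+(L/r_k)^d\big)\le C_Lr^D\Bs .
\]
Each particle lies in at most $C\log L$ blocks. The Cauchy--Schwarz inequality thus gives
\[
|v|^2+\|M\|_{\rm HS}^2\le C_L\sum_B\sigma_B,\qquad |Ma|^2\le C_L\sum_B\sigma_B\sum_j\eta_B(q_j)|a_j|^2 .
\]
This proves 2. The pointwise bounds give $|v_i^B|\le C_Lr$ and $|M^B_{ij}|\le C_Lr\,\eta_B(q_j)$. These imply the claims in 3, except those on $\partial_tv_i$ and $\sum_jM_{ij}$.

For these two claims, change the data $(\lambda,\varphi)$ by $\varsigma$ in $C^1$. By Lemma~\ref{l:rep}, $f$ changes by at most $CK\varsigma$. The relative changes of $z$ and $\pi_B$ are $O(\varsigma)$, and $\chi_B$ does not change. So $v_i$ changes by at most $C_Lr\varsigma$, which bounds $\partial_tv_i$. Because we averaged over the grids, translating all particles by $h$ has the same effect as translating the data by $-\ep h$. This bounds $\sum_jM_{ij}$.

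\emph{Step 7: Proof of 4.} By Step 5, $\nu(\Rs^2)\le CK^2L^{2d}$. By Lemma~\ref{l:crowd}, the event $\{\cN>0\}$ thus contributes $O(1)$ to $\nu(|\Rs|)$. On its complement all cut-offs equal one, so $\Rs=\delta(a)+O(1)$ with $a=\sum_{B\in\cB_n}f_B\theta_B$. Using~\eqref{ibp} twice, together with~\eqref{Ddelta},
\[
\nu(\delta(a)^2)\le C\nu\int a^2dx+C\nu\iint|D_ya(x)|^2dx\,dy .
\]
By~\eqref{fB} and Lemma~\ref{l:rep}, $\nu(f_B^2)\le CK^2r^{-d}$. Further, $|D_yf_B|\le CK\min(1,\eta_B(y)/Z_B)$, and $Z_B\ge cr^d$ except with probability $e^{-cr^d}$. Both integrals are therefore at most $CK^2(L/r)^d$.
\end{proof}

\section{Derivation of the closed model}\label{s:dyn}

In this section $\Q$ has a bounded density with respect to $\PP$, so that all polynomial moments of $N$ and $p$ are finite. We write $\Hs=H(\Q|\PP)$ and $H(t)=H(\mu_t|\nu_t)$. For a vector field $W$ in the momentum variables, let $\partial^*W=\zeta\cdot W-\nabla_p\cdot W$. In particular, $\partial^*(M\zeta)=\zeta\cdot M\zeta-\tr M$ for any matrix $M(q)$. Let $M_\varphi$ be the block diagonal matrix with $(M_\varphi a)_i=(a_i\cdot\nabla)\varphi(\ep q_i)$.

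\subsection{Entropy balance}

Define $\mathsf d=mD_tu+m^{-1}(\nabla\lambda+\gamma_0u-E)$. It vanishes under (I) and is $O(m)$ under (D). Let
\begin{equation}\label{Theta}
\Theta=-\bar G_u-\partial^*(M_u\zeta)-L\,u\cdot\A\zeta-\mathsf d\cdot\zeta .
\end{equation}
We derive Yau's inequality by F\"ollmer's time reversal argument~\cite{Fol}, which needs no smoothness of $\mu_t$.

\begin{lemma}\label{l:Yau}
Under $\Q$, the drift of $p$ gains an adapted term $\tau\Gamma b$, with $H(0)+\frac\tau4\EQ\int_0^Tb\cdot\Gamma b\,dt\le\Hs$. For almost every $t$ there is $S\in L^2(\mu_t)$ with $\EQ\,\partial^*W=\EQ\,W\cdot S$ for all test fields $W$. With $\cI=\tau\,\EQ\,S\cdot\Gamma S$, we have
\begin{equation}\label{Yau}
H(t)+\frac12\int_0^t\cI\,ds\le2\Hs+\int_0^t\EQ\Theta\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The first claim is Girsanov's theorem under finite entropy~\cite{Leo}. Let $\hat\PP$ be the law on $[0,t]$ of the following process. It has law $\nu_t$ at time $t$. Read backwards, it is the diffusion with velocity $-\tau p$, momentum drift $-\tau(F+\ep E+\Gamma(p-2mu))$, and covariance $2\tau\Gamma$.

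Both $\PP$ and $\hat\PP$ are Girsanov transforms of the stationary process with $E=0$, whose reversal has momentum drift $-\tau(F+\Gamma p)$. The tilts depend only on $(s,q)$, so their forward and backward integrals against $dp$ agree. It\^o's formula for $\log\psi$ then gives $d\PP/d\hat\PP=\exp\int_0^t\Theta'ds$, where
\begin{align*}
-\Theta'&=\big(\partial_s+\tau p\cdot\nabla_q+\tau(F+\ep E)\cdot\nabla_p\big)\log\psi+L\,u\cdot\Gamma\zeta\\
&=\Sigma_u+\la\omega,D_t\lambda\ra-\partial_s\log\Xi+\partial^*(M_u\zeta)+L\,u\cdot\A\zeta+\mathsf d\cdot\zeta .
\end{align*}
Now $D_t\lambda=-P'\nabla\cdot u$. By Lemma~\ref{l:orth}, $\partial_s\log\Xi=\nu\la\omega,\partial_s\lambda\ra=\nu(G_u)$. So $\Theta'=\Theta$.

Apply Girsanov's theorem to the reversed process. Under $\Q$, its drift differs from that of $\hat\PP$ by some $\tau\Gamma\hat b$, and
\[
H(t)+\frac\tau4\EQ\int_0^t\hat b\cdot\Gamma\hat b\,ds\le H(\Q|_{[0,t]}\,|\,\hat\PP)\le\Hs+\int_0^t\EQ\Theta\,ds .
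\]
Let $W(s,q,p)$ be smooth and compactly supported. Its backward and forward integrals against $dp$ differ by $2\tau\int\nabla_p\cdot(\Gamma W)\,ds$. Taking expectations and inserting the two drifts,
\[
2\,\EQ\int\partial^*(\Gamma W)\,ds=\EQ\int W\cdot\Gamma(b+\hat b)\,ds .
\]
As $\Gamma$ is invertible, we may take for $S$ the conditional expectation of $(b+\hat b)/2$ given the present state. Then $\cI\le\frac\tau2\EQ(b\cdot\Gamma b+\hat b\cdot\Gamma\hat b)$, which gives~\eqref{Yau}.
\end{proof}

By approximation, the identity for $S$ extends to the fields used below. These are affine in $\zeta$, with measurable coefficients that are bounded polynomially in $N$.

\subsection{The replacement estimate}

Under (I), we take $r\asymp L^{\alpha/(3d+4)}$. Under (D), we take $r^D\asymp m^{-2}e^{-C_2K}$, with $C_2$ large. In both cases Proposition~\ref{p:dec} applies, and $(L/r)^d\le C_LL^de_L$.

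\begin{prop}\label{p:rep}
For smooth $\varphi$, $\varsigma>0$ and $t\le T$,
\begin{multline*}
\Big|\int_0^t\EQ\bar G_\varphi\,ds\Big|+\int_0^t\Big(|\EQ\,\partial^*(M_\varphi\zeta)|+L|\EQ\,\varphi\cdot\A\zeta|+|\EQ\,\mathsf d\cdot\zeta|\Big)ds\\
\le\varsigma\Big(H(t)+\int_0^t\cI\,ds\Big)+C\Hs+CK\Big(\frac Lr\Big)^d+CK\int_0^tH(s)\,ds .
\end{multline*}
\end{prop}

\begin{proof}
Let $\Bs=H(s)+(L/r)^d$. Lemma~\ref{l:crowd} gives
\begin{equation}\label{en}
\EQ(N+\cN_0+|\zeta|^2)\le C(H(s)+L^d)\le Cr^d\Bs .
\end{equation}
We call a quantity \emph{admissible} if, for each $\varsigma>0$, it is bounded in absolute value by $\varsigma\cI+C(\tau\EQ\,b\cdot\Gamma b+K\Bs)$. The time integral of such a quantity obeys the required bound. By Proposition~\ref{p:dec}, $\EQ\Rs$ is admissible.

\emph{Step 1: The corrector.} Let $\Phi=\zeta\cdot v$. Under $\Q$, the drift of $\zeta$ is
\[
\tau\big(F+\ep\nabla\lambda-\Gamma\zeta+\Gamma b-m\A u\big)-\mathsf d-M_u\zeta .
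\]
The process $v(t,q(t))$ is absolutely continuous, with derivative $\partial_tv+\tau Mp$. Hence
\begin{equation}\label{cor}
\int_0^t\EQ\dv v\,ds=\tau^{-1}\big[\EQ\Phi\big]_0^t-\int_0^t\EQ(T_1+T_2+T_3)\,ds,
\end{equation}
where
\begin{gather*}
T_1=\zeta\cdot Mp-\tr M,\qquad T_2=v\cdot\Gamma(b-\zeta)-m\,v\cdot\A u,\\
T_3=\tau^{-1}\big(\zeta\cdot\partial_tv-v\cdot\mathsf d-v\cdot M_u\zeta\big).
\end{gather*}
Under $\nu$, the vector $\zeta$ is a standard Gaussian given $q$. The entropy inequality therefore gives
\[
\tau^{-1}|\EQ\Phi|\le\varsigma H+C\tau^{-2}\EQ|v|^2\le2\varsigma\Bs ,
\]
since $\tau^{-2}C_Lr^D\to0$ in both regimes. This controls the boundary terms. Moreover, $\EQ\,v\cdot\Gamma\zeta=\EQ\,v\cdot\Gamma S$, so that
\begin{equation}\label{T2b}
|\EQ T_2|\le\varsigma\cI+\tau\EQ\big(b\cdot\Gamma b+m^2u\cdot\A u\big)+C\tau^{-1}\EQ\,v\cdot\Gamma v .
\end{equation}
It remains to show that the $\EQ T_i$ and the three other terms in the statement are admissible.

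\emph{Step 2: Assumption (D).} Here $\cI=m^{-2}\EQ|S|^2$, so
\begin{equation}\label{CS}
|\EQ\,\partial^*W|\le\varsigma\cI+Cm^2\EQ|W|^2 .
\end{equation}
Also $\A=0$ and $\tau^{-1}+\tau^{-1}\gamma\le Cm^2$. By the choice of $r$, we have $C_Lm^2r^D\to0$ for each of the finitely many factors $C_L$ that occur. Then~\eqref{en} and~\eqref{CS} settle $\partial^*(M_\varphi\zeta)$ and $\mathsf d\cdot\zeta$. Inequality~\eqref{T2b} and Proposition~\ref{p:dec}.2 settle $T_2$. For $T_3$ we find
\[
|\EQ T_3|\le\varsigma\cI+C_Lm^6r^{2+d}\Bs+m^2\EQ|v|^2+Cm^4r^d\Bs,
\]
which is admissible.

Finally, $T_1=\partial^*(M\zeta+mMu)$. From $|M\zeta|^2-\|M\|_{\rm HS}^2=\partial^*(M^{\mathsf T}M\zeta)$ we obtain
\[
\EQ|M\zeta|^2\le2\,\EQ\|M\|_{\rm HS}^2+C_Lr^{2D}\EQ|S|^2 .
\]
Using Proposition~\ref{p:dec}.2 and $m^2r^d\le1$,
\[
m^2\EQ|M\zeta+mMu|^2\le C_Lm^2r^D\Bs+C_Lm^4r^{2D}\cI=o(1)(\Bs+\cI).
\]
By~\eqref{CS}, $\EQ T_1$ is admissible.

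\emph{Step 3: Assumption (I).} Now $\tau=L$, $m=1$ and $\mathsf d=0$. The bounds on $\kappa$ give
\begin{equation}\label{Ilow}
\cI\ge\gamma_0\EQ|S|^2+\frac{L^\alpha}2\EQ\sum_{|q_i-q_j|\le L^\alpha}|S_i-S_j|^2,\qquad
\sum_{i,j}\kappa(q_i-q_j)(1+|q_i-q_j|^2)\le C\cN_0 .
\end{equation}
By the choice of $r$ and by~\eqref{en}, any term bounded by
\begin{equation}\label{small}
C_LL^{-\alpha}r^{2d+3}\,\EQ(\cN_0+|\zeta|^2)
\end{equation}
is admissible. We have $L\varphi\cdot\A\varphi\le C\ep\cN_0$, and likewise for $u$. This settles the term $L\,\EQ\,\varphi\cdot\A\zeta=L\,\EQ\,\varphi\cdot\A S$. Proposition~\ref{p:dec}.3 gives $\ep\,v\cdot\Gamma v\le C_L\ep r^2\cN_0$ and $|T_3|\le C_L\ep r(N+|\zeta|^2)$. This settles $T_2$ and $T_3$.

The thermostat controls only differences of momenta. For $T_1$ we therefore use the approximate translation invariance of $v$. Write $i\sim j$ if $i\ne j$ and $|q_i-q_j|\le r^2$. Let $W$ be the field defined by $a\cdot W=\sum_{i\sim j}\zeta_i\cdot M_{ij}(a_j-a_i)$ for all $a$. Then
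\[
\partial^*W=\sum_{i\sim j}\big[\zeta_i\cdot M_{ij}(\zeta_j-\zeta_i)+\tr M_{ij}\big],
\]
whereas
\[
T_1=\sum_{i\ne j}\big[\zeta_i\cdot M_{ij}(p_j-p_i)+\tr M_{ij}\big]+\sum_i\big[\zeta_i\cdot M_i\,p_i-\tr M_i\big],\qquad M_i=\sum_jM_{ij}.
\]
By Proposition~\ref{p:dec}.3, $|M_i|\le C_L\ep r$, and $|M_{ij}|\le L^{-10d}$ for $|q_i-q_j|>r^2$. Recall also that $N\le L^{2d}$ wherever $v\neq0$. For $i\sim j$, the vectors $p_j-p_i$ and $\zeta_j-\zeta_i$ differ by at most $C\ep r^2$. Hence
\[
|T_1-\partial^*W|\le C_L\ep r^{d+3}(N+|\zeta|^2).
\]
Since $r^2\le L^\alpha$,~\eqref{Ilow} gives
\begin{equation}\label{near}
|\EQ\,\partial^*W|=\Big|\EQ\sum_{i\sim j}\zeta_i\cdot M_{ij}(S_j-S_i)\Big|\le\sqrt\cI\,\big(C_LL^{-\alpha}r^{2d+2}\,\EQ|\zeta|^2\big)^{1/2}.
\end{equation}
By~\eqref{small}, $\EQ T_1$ is admissible.

It remains to treat $\partial^*(M_\varphi\zeta)$, in which we may replace $M_\varphi$ by its symmetric part $M'$. Partition $\Lambda$ into cubes of side $r$. Let $\Pi$ be the orthogonal projection of $\mathbb R^{dN}$ onto the vectors that are constant on each cube. Then
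\begin{equation}\label{Pi}
\partial^*(M'\zeta)=\partial^*\big((I-\Pi)M'(I+\Pi)\zeta\big)+\partial^*(\Pi M'\Pi\zeta).
\end{equation}
By~\eqref{Ilow}, $\EQ|(I-\Pi)S|^2\le2L^{-\alpha}\cI$. So the first term has expectation at most $C\sqrt\cI\,(L^{-\alpha}\EQ|\zeta|^2)^{1/2}$ in absolute value. The second term is bounded by $C(|\Pi\zeta|^2+(L/r)^d)$. As $\Pi$ has rank at most $d(L/r)^d$, the entropy inequality gives $\EQ|\Pi\zeta|^2\le C\Bs$. Both terms are admissible.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

Insert Proposition~\ref{p:rep}, with $\varphi=u$ and $\varsigma=1/4$, into~\eqref{Yau}. Gronwall's lemma yields
\begin{equation}\label{main}
\sup_{t\le T}H(t)+\int_0^T\cI\,ds\le C_L(\Hs+L^de_L).
\end{equation}
The bound on $H(t)$ extends to every $\Q$ by truncating $d\Q/d\PP$, since the entropy is lower semicontinuous.

Let $0<\varsigma\le1$. By Lemma~\ref{l:rep} and the Gaussian law of $\zeta$, both $\overline{\la\omega,g\ra}$ and $\zeta\cdot\varphi$ have log-Laplace transform at most $C\varsigma^2L^d$ at $\pm\varsigma$. Note that $\ep^2+\ep^d\le Ce_L$. The entropy inequality, Lemma~\ref{l:Mayer} and~\eqref{main} give
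\begin{equation}\label{linstat}
\EQ|\la\rho_\ep-\rho,g\ra|+\ep^d\,\EQ|\zeta\cdot\varphi|\le C\varsigma+C_L\varsigma^{-1}(\ep^d\Hs+e_L).
\end{equation}
Taking $\Q=\PP$ and $\varsigma=\sqrt{e_L}$ completes part 1, because $j_\ep=u\rho_\ep+\ep^d\sum_i\zeta_i\delta_{\ep q_i}$ under (I).

For part 2, substitute $p_i=\zeta_i+mu$ in $\mathcal T$. By Lemma~\ref{l:orth},
\begin{equation}\label{Rform}
\cR_t(\varphi)=\ep^d\int_0^t\big[\bar G_\varphi+\partial^*(M_\varphi\zeta)-L\varphi\cdot\A\zeta-Lm\,\varphi\cdot\A u\big]ds+O(\ep^2).
\end{equation}
The last term in the bracket is at most $C\ep\cN_0$ under (I), and it vanishes under (D). Proposition~\ref{p:rep},~\eqref{en} and~\eqref{main} give
\begin{equation}\label{RQ}
|\EQ\cR_t(\varphi)|\le C_L(\ep^d\Hs+e_L).
\end{equation}
We conclude with the variational formula
\begin{equation}\label{var}
\log\E e^Y=\sup_\Q\big(\EQ Y-H(\Q|\PP)\big),
\end{equation}
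in which bounded densities suffice. It gives $\log\E\exp(\pm L^d\cR_t(\varphi)/C_L)\le L^de_L$. \qed

\section{Fluctuations: proofs of Theorems~\ref{T2} and~\ref{T3}}\label{s:fl}

\subsection{Duality}

Under (I), we solve backwards the adjoint of~\eqref{lin},
\[
\partial_tg+P'\nabla\cdot\varphi+E\cdot\varphi-u\otimes u:\nabla\varphi=0,\qquad
\partial_t\varphi+\nabla g+(\nabla\varphi+\nabla\varphi^{\mathsf T})u-\gamma_0\varphi=0 .
\]
We start from zero after time $T$ and add $(g_k,\varphi_k)$ at time $t_k$. As $P'>0$, this is a symmetrisable hyperbolic system, and its solution is smooth between the times $t_k$. Under (D), we solve $\partial_tg+P'\Delta g+E\cdot\nabla g=0$ in the same way, and put $\varphi=\nabla g$.

Let $\iota=1$ under (I) and $\iota=0$ under (D). Duality gives $\Var\tilde\cX=\sigma_0^2+\sigma_1^2$, where
\[
\sigma_0^2=\int\Big(\frac{\rho}{P'}(g+\iota u\cdot\varphi)^2+\iota\rho|\varphi|^2\Big)\Big|_{t=0},\qquad
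\sigma_1^2=2\gamma_0\int_0^T\!\!\int\rho|\varphi|^2 .
\]
For the particles,~\eqref{mom} gives
\[
\cX_\ep=\cX^0+\mathcal M_T(\varphi)+\cR',\qquad \cX^0=\big(\la\rho_\ep-\rho,g\ra+\iota\la j_\ep-j,\varphi\ra\big)\big|_{t=0}.
\]
Under (I), $\cR'=\cR_T(\varphi)$. Under (D), $\cR'$ also contains terms $m^2\la\rho_\ep,g'\ra$ and $m^2\la j_\ep,\varphi'\ra$ with smooth $g',\varphi'$, at fixed times or integrated in time. Since $m^2j_\ep=m^2u\rho_\ep+\ep^dm\sum_i\zeta_i\delta_{\ep q_i}$, the entropy inequality bounds their $\Q$-expectations by $C(\ep^d\sup_tH(t)+m^2)$. Thus $\cR'$ satisfies~\eqref{RQ} in both regimes.

\subsection{Laplace asymptotics}

Write $a=a_L$ and $s=a^2L^d$. Call a random variable $Y$ \emph{negligible} if $\log\E e^{kY}\le o(s)$ for every fixed $k\in\mathbb R$. Since $aC_L\to0$ and $C_Le_L/a\to0$,~\eqref{RQ} and~\eqref{var} show that $Y'=aL^d\cR'$ is negligible.

Write the quadratic variation of $aL^d\mathcal M_T(\varphi)$ as $s\sigma_1^2+Y''$. We use~\eqref{QV},~\eqref{en}, and~\eqref{linstat} with $\varsigma=\max(a,\sqrt{e_L})$, to get
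\[
|\EQ Y''|\le aC_L\Hs+o(s).
\]
So $Y''$ is negligible as well. This step needs no lower bound on $a$.

Next, fix $k\in\mathbb R$ and integrate out $\zeta$ at time $0$. With $h=ka(g+\iota u\cdot\varphi)+\frac12\iota k^2a^2|\varphi|^2$, we find
\[
\log\E e^{kaL^d\cX^0}=\log\nu_0(e^{\la\omega,h\ra})-kaL^d\int\rho\,(g+\iota u\cdot\varphi).
\]
Expand the first term to second order, and apply Lemma~\ref{l:Mayer} along the segment from $\lambda$ to $\lambda+h$. The result is
\begin{equation}\label{init}
\log\E e^{kaL^d\cX^0}=\tfrac12k^2s\,(\sigma_0^2+o(1))+O\big(aL^d\|\rho_1-\rho\|_\infty\big).
\end{equation}
The last term is $o(s)$, because $\ep^2\le Ce_L\ll a$. Given $N$, the quadratic variation of $\mathcal M$ is bounded, so its stochastic exponential is a martingale. Hence $U_k=kaL^d(\cX^0+\mathcal M_T(\varphi))-\frac12k^2Y''$ satisfies
\[
\log\E e^{U_k}=\tfrac12k^2s\,(\Var\tilde\cX+o(1)).
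\]
The difference $U_k-kaL^d\cX_\ep$ is a linear combination of $Y'$ and $Y''$, and is negligible. H\"older's inequality gives
\[
\log\E e^{aL^d\cX_\ep}\le k^{-1}\log\E e^{U_k}+o(s)\quad\text{for }k>1,
\]
and the reverse inequality, up to $o(s)$, for $0<k<1$. Letting $k\to1$ proves~\eqref{Lap}.

Under (I) we have $s\to\infty$, and the G\"artner--Ellis theorem completes Theorem~\ref{T2}.1. Under (D), the conditions on $b$ say that $e_L\le L^{-d/2-\delta_0}$ for some $\delta_0>0$. We may then take $a=L^{-d/2}$. Applied to all multiples of $\cX_\ep$,~\eqref{Lap} is the convergence of the moment generating function of $L^{d/2}\cX_\ep$ to that of $\tilde\cX$. This proves Theorem~\ref{T3}.

\subsection{The inertial regime at equilibrium}

Let $\rho$ be constant, $u=E=0$, and $a=L^{-d/2}$. The last term in~\eqref{init} is now exponentially small. The argument above, without $Y'$, shows that $L^{d/2}(\cX^0+\mathcal M_T(\varphi))\to\tilde\cX$ in law. It remains to prove that $\E|\cR_T(\varphi)|=o(L^{-d/2})$.

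The measure $\PP$ is stationary, $\Theta=0$, and the last two terms in~\eqref{Rform} vanish. Let $d\Q/d\PP\le2$. Then Lemma~\ref{l:Yau} gives
\[
\int_0^T(\cI+\tau\EQ\,b\cdot\Gamma b)\,dt\le C .
\]
We revisit the proof of Proposition~\ref{p:rep}, and claim that every term is at most $CK(L/r)^{d/2}$. Throughout we use $\EQ Y\le2\E Y$ for $Y\ge0$, and the Cauchy--Schwarz inequality in place of Young's.
\begin{itemize}
\item For $\Rs$, this is Proposition~\ref{p:dec}.4. For $\partial^*W$, it follows from~\eqref{near}.
\item Since $u=0$, we have $T_1-\partial^*W=\partial^*(M''\zeta)$ with $\|M''\|_{\rm op}\le C_L\ep r$, and $T_3=\partial^*(\ep\,\partial_tv)$. The bound $\cI\ge\gamma_0\EQ|S|^2$ shows that these contribute at most $C_L\ep rL^{d/2}$.
\item The terms $T_2$ and $L\varphi\cdot\A\zeta$, and the boundary terms in~\eqref{cor}, contribute at most $C_L\ep^{1/2}rL^{d/2}$.
\item The first term in~\eqref{Pi} contributes at most $CL^{(d-\alpha)/2}$. The second contributes at most $C(\E|\Pi\zeta|^2)^{1/2}\le C(L/r)^{d/2}$, again by $\cI\ge\gamma_0\EQ|S|^2$.
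\end{itemize}
By the choice of $r$, the claim follows. Thus $|\EQ\cR_T(\varphi)|\le CK(Lr)^{-d/2}$. Apply this to $\Q=\PP$ and to $d\Q/d\PP\propto1+\mathbf 1\{\cR_T(\varphi)>0\}$. We obtain $\E|\cR_T(\varphi)|\le CK(Lr)^{-d/2}$, which proves Theorem~\ref{T2}.2. \qed

\appendix
\section{Auxiliary tools}\label{app}

\subsection{Static estimates for local Gibbs measures}

Let $\rho_1$ be the intensity of $\omega$ under $\nu$. Define the operator $\mathcal C$ by $\Cov(\la\omega,g\ra,\la\omega,h\ra)=\int_\Lambda g\,\mathcal Ch$.

\begin{lemma}\label{l:Mayer}
We have $\rho_1=\rho+O(\ep^2)$ uniformly on $\Lambda$. The error is exponentially small if $\lambda$ is constant. For $h\in C^1(\mathbb T^d)$, we have $\mathcal Ch=\mathsf p''(\lambda)h+O(\ep\|h\|_{C^1})$.
\end{lemma}

\begin{proof}
The Mayer expansion~\cite{Pen,Rue} reads
\[
\rho_1(x_0)=\sum_{n\ge0}\frac1{n!}\int\phi_n(x_0,\dots,x_n)\prod_{l=0}^ne^{\lambda(\ep x_l)}dx_1\cdots dx_n,\qquad \int|\phi_n|\le(n+1)^{n-1}C_V^n .
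\]
It converges geometrically because $\vartheta<1/e$, so the terms with $n\ge L/(4R)$ are exponentially small. In the other terms, $\phi_n$ is the same as on $\mathbb R^d$. It is supported in $|x_l-x_0|\le nR$, and is invariant under reflection about $x_0$. Expand $\lambda$ around $\ep x_0$. The zeroth order gives $\mathsf p'(\lambda)$, and the first order vanishes by symmetry. Finally, $\mathcal Ch$ is the derivative of $\rho_1$ in the direction $h$, and the same expansion applies to it.
\end{proof}

\begin{lemma}\label{l:crowd}
Fix $c_0>0$. If $C_0$ is large, then
\[
\log\nu\big(e^{c(\cN_0+|\zeta|^2)}\big)\le CL^d,\qquad \log\nu(e^{c\cN})\le1,\qquad \sup_x\nu(\cN(\omega+x))\le L^{-2d-2}.
\]
\end{lemma}

\begin{proof}
Fix a set $\mathcal D$ of cells and condition on the configuration outside them. The conditional partition function is at least $1$, we have $V\ge0$, and $k$ particles in one cell have energy at least $V(0)k(k-1)/4$. Hence
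\[
\nu(N_\Delta=k_\Delta\text{ for all }\Delta\in\mathcal D)\le\prod_{\Delta\in\mathcal D}Ce^{-c'k_\Delta^2}.
\]
Expanding the product, for $h\ge0$ we get $\nu(\prod_\Delta(1+h(N_\Delta)))\le(1+C\sum_kh(k)e^{-c'k^2})^{CL^d}$. Together with $\nu(e^{|\zeta|^2/4}\,|\,q)=2^{dN/2}$, these bounds give all three claims.
\end{proof}

\subsection{Representation by the birth and death dynamics}

The next lemma uses the commutation relation for the continuum Glauber dynamics, as in~\cite{KL}. The passage from a covariance identity to concentration follows~\cite{HP}. Fix $c_1>0$ with $3\vartheta e^{c_1R}<2$, and let $\eta(x)=e^{-c_1|x|}$.

\begin{lemma}\label{l:rep}
Let $|D_xY|\le a(x)\le C$. Then $\bar Y=\delta(f)$, where $f=f[\lambda,Y]$ is linear in $Y$, is covariant under translations, and satisfies $|f|\le C\sup a$. Moreover,
\[
\log\nu(e^{\bar Y})\le C\int_\Lambda a^2 .
\]
Suppose in addition that $|\nabla_xD_xY|\le C$, and that $D_xD_yY=0$ for $|x-y|>C$. Then
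\[
|\nabla_xf|\le C,\qquad |D_yf(x,\omega)|+|\nabla_yD_yf(x,\omega)|\le C\eta(x-y),
\]
and $|f[\lambda,Y]-f[\lambda',Y]|\le C\|\lambda-\lambda'\|_\infty$ whenever $\lambda'$ satisfies the same activity bound.
\end{lemma}

\begin{proof}
\emph{Step 1: Construction.} Let $\mathcal GY=-\delta(DY)$. This is the generator of the non-explosive process with birth rate $z$ and unit death rate. Its resolvent satisfies $\|(k-\mathcal G)^{-1}\|_{\infty\to\infty}\le1/k$. For any bounded $f$, a direct computation gives
\begin{equation}\label{Ddelta}
D_y\delta(f)=f(y,\omega)+\delta(D_yf)+\int z(x,\omega)\hat V(x-y)f(x,\omega+y)\,dx .
\end{equation}
Since $\int z\hat V\le\vartheta<1$, the equation
\begin{equation}\label{fix}
(1-\mathcal G)f(y,\cdot)=D_yY-\int z(x,\omega)\hat V(x-y)f(x,\omega+y)\,dx
\end{equation}
has a unique bounded solution. By iteration, $|f(y,\cdot)|\le\tilde a(y):=\sum_{k\ge0}(\vartheta C_V^{-1}\hat V*)^ka(y)$.

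Let $f_2(y,y',\omega)=D_{y'}f(y,\omega)$. Abbreviate $z=z(x,\omega)$, $\hat V=\hat V(x-y)$ and $\hat V'=\hat V(x-y')$. Applying $D_{y'}$ to~\eqref{fix} and using~\eqref{Ddelta}, we get
\begin{equation}\label{fix2}
\begin{aligned}
(2-\mathcal G)f_2(y,y',\cdot)={}&D_yD_{y'}Y+\int z\hat V\hat V'f(x,\omega+y+y')\,dx\\
&-\int z\hat V'f_2(y,x,\omega+y')\,dx-\int z\hat Vf_2(x,y',\omega+y)\,dx .
\end{aligned}
\end{equation}
The first two terms on the right are symmetric in $(y,y')$. The supremum $A$ of the antisymmetric part of $f_2$ thus satisfies $2A\le2\vartheta A$, so $f_2$ is symmetric. Consequently $\delta(D_yf)=-\mathcal Gf(y,\cdot)$, and~\eqref{Ddelta} and~\eqref{fix} give $D_y\delta(f)=D_yY$. As $\delta(f)$ has mean zero, $\delta(f)=\bar Y$.

\emph{Step 2: Concentration.} For $0\le t\le1$,~\eqref{ibp} gives
\[
\frac d{dt}\nu(e^{t\bar Y})=\nu\int fz\,D_xe^{t\bar Y}dx\le C\,\nu(e^{t\bar Y})\int\tilde a\,a .
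\]
Since $\|\tilde a\|_2\le\|a\|_2/(1-\vartheta)$, the claim follows.

\emph{Step 3: Regularity.} Let $A_0=\sup|f_2|/\eta(y-y')$. The first two terms in~\eqref{fix2} have finite range. Hence $2A_0\le C+2\vartheta e^{c_1R}A_0$, and $A_0\le C$.

In the next two estimates, $\nabla_y$ stands for a difference quotient with a fixed small increment, so that all suprema are finite a priori. By symmetry of $f_2$, we have $\nabla_yf(x,\omega+y)=D_x\nabla_yf(y,\omega)$. So~\eqref{fix} gives $A_1\le C+2\vartheta A_1$ for $A_1=\sup|\nabla_yf(y,\omega)|$. Likewise, $\nabla_yf_2(x,y',\omega+y)=D_x\nabla_yf_2(y,y',\omega)$. So~\eqref{fix2} gives
\[
2A_2\le C+(\vartheta e^{c_1R}+2\vartheta)A_2\qquad\text{for }A_2=\sup|\nabla_yf_2|/\eta(y-y').
\]
Thus $A_1,A_2\le C$, uniformly in the increment.

Finally, let $f'=f[\lambda',Y]$, with corresponding $z'$, and put $Y'=\int(z'-z)f'dx$. Then $\delta(f')=Y+Y'+\text{const}$. Since $D_yf'(x)$ is symmetric, $f'$ solves~\eqref{fix} for $Y+Y'$. Therefore $f'-f=f[\lambda,Y']$. The bounds just proved give $|D_yY'|\le C\|\lambda-\lambda'\|_\infty$.
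\end{proof}

\subsection{A flux between two densities}

The following is a form of Bogovskii's formula~\cite{Bog}.

\begin{lemma}\label{l:flux}
Let $g,g'$ be Lipschitz functions supported in a cube of side $2r\ge2$. Set
\[
w[g,g'](x)=\int_0^1\!\!\int_{\mathbb R^d}y\,g(x-ty)\,g'(x+(1-t)y)\,dy\,dt .
\]
Then $w[g,g']$ is supported in the cube, and
\[
\nabla\cdot w[g,g']=g\int g'-g'\int g,\qquad \partial_lw[g,g']=w[\partial_lg,g']+w[g,\partial_lg'].
\]
For bounded $g,g'$ supported in the cube, we have $|w[g,g']|\le Cr^{d+1}\|g\|_\infty\|g'\|_\infty$. If one of them is supported in a ball of radius $R$, the factor $r^{d+1}$ improves to $r^d\log(2r)$.
\end{lemma}

\begin{proof}
The point $x$ lies on the segment between the two arguments, which gives the support. The divergence of the integrand is $-\partial_t[g(x-ty)g'(x+(1-t)y)]$, which gives the first identity. The second identity is immediate. The bounds follow from $|y|\le Cr$ and, in the last case, from $\int_0^1\min(r^d,t^{-d})\,dt\le Cr^{d-1}\log(2r)$.
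\end{proof}

\end{document}
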